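\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\1}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bN}{\mathbf N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\tT}{\widetilde{\mathcal T}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\ser}{\mathbin{\|}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\trel}{T_{\rm rel}}

\begin{document}
\title{The scaling limits of the low temperature East model}
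\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behaviour of the stationary East process when the density $q$ of vacancies tends to zero, space is measured in units of $1/q$ and time in units of the relaxation time. This problem was posed by Aldous and Diaconis. We construct a family $X^\theta$, $\theta\in\mathbb R/\mathbb Z$, of Markov processes which are reversible for the Poisson point process. Each is the limit of explicit spatial birth and death processes with vanishing range and diverging rates. We prove that, up to a constant change of time, the rescaled East process converges to $X^\theta$ along every sequence on which $\log_2(q^{-1}\log_2q^{-1})$ tends to $\theta$ modulo one. The limits have continuous paths in the Hausdorff metric and are pairwise distinct, so the limit points of the East model are parametrized exactly by a circle. We also obtain the relaxation time up to a factor $1+o(1)$. The proof rests on a nonlinear renormalization map for the effective rates, which we show to be asymptotically exact from the lattice scale up to the equilibrium scale.
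\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Kinetically constrained models are spin systems with a product equilibrium measure, in which a spin can be resampled only when there are enough vacancies around it. They were designed to explain the slowing down of glasses by a purely dynamical mechanism; see \cite{HT} for a recent account. The East model \cite{JE} is the one dimensional model in which the constraint asks for a vacancy at the left neighbour. Its only parameter is the density $q$ of vacancies, and $q\downarrow0$ is the zero temperature limit.

Aldous and Diaconis \cite{AD} proved that the relaxation time $\trel$ is finite and that its logarithm is of order $\log^2(1/q)$. The constant was identified in \cite{CMRT}. Chleboun, Faggionato and Martinelli \cite{CFM} then computed the relaxation time up to a power of $q$ on all lengths $O(1/q)$, and later treated higher dimensions \cite{CFM2}. They also showed that all lengths of order $1/q$ relax on the same time scale, which rules out the description of the equilibrium dynamics proposed in \cite{SE}. The process itself is well understood in two regimes. For fixed $q$ and large volumes there is a moving front and cutoff \cite{Bl,GLM}. For fixed volumes and $q\downarrow0$ the dynamics is a hierarchical coalescence \cite{FMRT}.

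Neither regime contains the typical equilibrium dynamics at low temperature, which takes place on lengths $1/q$ and times $\trel$. Aldous and Diaconis \cite[Section 2.4]{AD} asked for a continuum limit on these scales. They conjectured that it is a Poisson system of particles, each of which emits waves that instantly resample an interval of random length to its right, and they noted that they had no formula for the rates, even a heuristic one. The question is restated for the half-line in \cite{CFM} as the missing part of the theory. Recent work in physics \cite{ZJ} approaches the dynamics through closure approximations, which do not capture the low temperature asymptotics.

In this paper we identify the limit. We first construct a family of \emph{continuum East processes} $X^\theta$, indexed by a phase $\theta\in\mathbb R/\mathbb Z$ (Theorem \ref{T1}). We then prove that the rescaled East process on the half-line converges to $X^\theta$ whenever $\log_2(q^{-1}\log_2q^{-1})\to\theta$ modulo one (Theorem \ref{T2}), and that the explicit time scale in this statement is asymptotically proportional to $\trel$ (Theorem \ref{T3}). Finally we show that different phases give different processes (Theorem \ref{T4}). As predicted in \cite{AD}, the limits are Markov and have Poisson marginals. They are, however, diffusions on a space of closed sets rather than jump processes, and they retain a trace of the dyadic structure of the lattice model.

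\subsection{Model and notation}
We identify a configuration with its set $\eta$ of vacancies. This is a subset of $\{1,2,\dots\}$ for the lattice model and a locally finite subset of $(0,\infty)$ in the continuum. In both cases there is an additional frozen vacancy at the origin. The \emph{gap} at $x>0$ is
\[
g_x(\eta)=x-\max\{y\in\eta\cup\{0\}:y<x\}.
\]
An interval is \emph{clean} if it contains no vacancy. In the East process $\eta(t)$, each site $x$ with $g_x=1$ is resampled at rate one, and it becomes vacant with probability $q$. We set $p=1-q$ and $\rho=q/p$. The product measure $\mu$ with vacancy density $q$ is reversible. The restriction of the process to $[1,N]$ is Markov. We write $-H_N$ for its generator and $\trel(N)$ for its inverse spectral gap, and $\trel=\sup_N\trel(N)$.

Let $\Pi$ be the law of the Poisson process of intensity one. For $x\in\eta$ put $\nabla_xf(\eta)=f(\eta)-f(\eta\setminus x)$, and for a kernel $w\ge0$ define
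\begin{equation}\label{form}
\cE_w(f)=\E\Big[\sum_{x\in\eta}w(g_x(\eta))\,(\nabla_xf(\eta))^2\Big].
\end{equation}
Here $\eta$ has law $\mu$ on $[1,N]$, or law $\Pi$ on $(0,L]$, according to the context. The East Dirichlet form is $\cD=p\,\cE_{\1_{\{1\}}}$. In both settings we have Mecke's formula
\begin{equation}\label{mecke}
\E\sum_{x\in\eta}F(\eta,x)=\E\int_{x\notin\eta}F(\eta\cup x,x)\,\nu(dx),
\end{equation}
where $\nu$ is $\rho$ times the counting measure on the lattice and Lebesgue measure in the continuum.

The conductance of two conductances $a,b\ge0$ in series is denoted by
\begin{equation}\label{series}
a\ser b=\frac{ab}{a+b}=\min_{\kappa\in[0,1]}\{\kappa^2a+(1-\kappa)^2b\},\qquad 0\ser0=0 .
\end{equation}
Positive constants $C,c$ may change from line to line. They may depend on $L$ and on the phase $\theta$, but never on $q$. We write $f\asymp g$ if $cg\le f\le Cg$.

\subsection{Graphical construction and basic coupling}\label{graphical}
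Each site carries a Poisson clock of rate one, and each ring carries a coin. A ring at $x$ is \emph{legal} if $g_x=1$, and in that case the coin gives the new state of $x$. Let $\tau_x$ be the time of the first legal ring at $x$. We use two standard facts (see \cite[Section 1.2]{CFM}).

First, given the history of $[1,y]$, the sites to the right of $y$ follow an East process driven by the trajectory of $y$, which acts as a time dependent boundary condition. Every such process preserves $\mu$. Second, run the process from $\emptyset$ and from an arbitrary $\eta$ with the same clocks and coins. The first legal ring at $x$ in the former is then legal in the latter, so $\tau_x$ is largest when the initial state is $\emptyset$.

\subsection{Some background}
We rely on the following three published results.
\begin{enumerate}[({B}1)]
\item For fixed $\ell$, $\trel(\ell)\asymp q^{-\lceil\log_2\ell\rceil}$, with constants depending on $\ell$ (\cite{FMRT} and \cite[Section 2.1]{CFM}).
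\item Let $0\le a<b\le N$ with $b\le\ell$ and $N-a\le\ell$, and let $\cD_{(a,b]}$ be the part of $\cD$ due to flips in $(a,b]$. Then on $[1,N]$ one has the two-block inequality of \cite{CMRT} (see also \cite[Section 5.1]{CFM}):
\[
\var(f)\le\frac{\trel(\ell)}{1-p^{(b-a)/2}}\big(\cD(f)+\cD_{(a,b]}(f)\big).
\]
\item Let $\cE_n,\cE$ be closed, densely defined, non-negative quadratic forms on a Hilbert space, set equal to $+\infty$ off their domains. Suppose that $\liminf\cE_n(f_n)\ge\cE(f)$ whenever $f_n\to f$ weakly, and that every $f$ is the strong limit of some $f_n$ with $\limsup\cE_n(f_n)\le\cE(f)$. Then the associated semigroups converge strongly \cite{Mo}.
\end{enumerate}

\section{Main results}
\subsection{The continuum East processes}
For $\alpha\in\mathbb R$ let
\begin{equation}\label{kernel}
v_\alpha(\ell)=(2/\pi)^\alpha\,2^{\alpha(\alpha+1)/2}\,\exp(-2^\alpha\ell).
\end{equation}
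\begin{definition}
$Y^\alpha$ is the birth and death process on $(0,\infty)$, started from $\Pi$, in which a vacancy at $x$ disappears at rate $v_\alpha(g_x)$ and new vacancies appear with intensity $v_\alpha(g_x)\,dx$.
\end{definition}
This is a nearest neighbour birth and death process of the kind studied in \cite{HS}. Its restriction to $(0,L]$ is a non-explosive jump process, reversible for $\Pi$, with Dirichlet form $\cE_{v_\alpha}$.

\begin{theoremA}[Construction]\label{T1}
Let $\theta\in\mathbb R$. As the integer $j$ tends to infinity, the semigroups of $Y^{\theta+j}$ converge strongly in $L^2(\Pi)$ to a strongly continuous symmetric Markov semigroup.
\end{theoremA}
We call the corresponding stationary Markov process $X^\theta$. It depends only on $\theta$ modulo one. Its restriction to $(0,L]$ is Markov; we write $\gap^\theta(L)$ for the spectral gap of this restriction, and $\gap^\theta=\inf_L\gap^\theta(L)$.

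\subsection{Scaling limit and relaxation time}
\begin{definition}[Phase]
We say that $q\downarrow0$ \emph{with phase} $\theta$ if there are integers $K=K(q)$ such that
\begin{equation}\label{phase}
\log_2\Big(\frac1q\log_2\frac1q\Big)=K+\theta+o(1).
\end{equation}
\end{definition}
Every phase occurs, and every sequence $q\downarrow0$ has a subsequence with a phase. To describe the time scale, let $V$ be the unique positive sequence such that
\begin{equation}\label{Vdef}
V(0)=1,\qquad V(z)=2\sum_{a=0}^zV(a)\ser V(z-a).
\end{equation}
Its first terms are $1,\,3,\,3+2\sqrt3$. With $K$ as in \eqref{phase}, put
\begin{equation}\label{Gamma}
\G=(q/2)^K\,V(2^K)/v_\theta(0).
\end{equation}

\begin{theoremA}[Scaling limit]\label{T2}
Let $q\downarrow0$ with phase $\theta$, and let $\eta(\cdot)$ be the stationary East process. Then the finite dimensional distributions of the point processes $q\,\eta(t/\G)$, $t\ge0$, converge to those of $X^\theta$. Moreover, for every $L$, the process
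\[
Z_t=\big(q\,\eta(t/\G)\cup\{0\}\big)\cap[0,L]
\]
converges weakly in the Skorokhod space of paths with values in the compact subsets of $[0,L]$, endowed with the Hausdorff metric. The limit has continuous paths.
\end{theoremA}

\begin{theoremA}[Relaxation time]\label{T3}
For every $\theta$ we have $0<\gap^\theta<\infty$. If $q\downarrow0$ with phase $\theta$, then
\[
\trel=\frac{1+o(1)}{\G\,\gap^\theta}.
\]
Similarly, $\G\,\trel(\lfloor L/q\rfloor)\to1/\gap^\theta(L)$ for all but countably many $L>0$.
\end{theoremA}

\begin{theoremA}[The phase is not forgotten]\label{T4}
As $L\downarrow0$ we have $\gap^\theta(L)\asymp\max_{j\ge0}v_{\theta+j}(L)$. If $\theta-\theta'\notin\mathbb Z$, then no constant change of time turns $X^\theta$ into $X^{\theta'}$.
\end{theoremA}
Thus the limit points of $q\,\eta(t\,\trel)$ are exactly the processes $X^\theta(t/\gap^\theta)$. Convergence holds along a sequence $q\downarrow0$ if and only if the sequence has a phase.

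\begin{remark}
A wave of macroscopic length would produce a jump in the Hausdorff metric, so the waves of \cite{AD} are not instantaneous in the limit. Since $(0,L]$ is clean with probability $e^{-L}$, Theorem \ref{T2} also gives, by conditioning, the scaling limit of the process started from the single frozen vacancy. We do not treat quenches from a high density of vacancies.
\end{remark}
\begin{remark}
By Lemma \ref{V}, $1/\G=K!\,q^{-K}2^{-\binom K2}(2/\pi)^{K+o(K)}$, in agreement with \cite[Theorem 2]{CFM}. We have no closed formula for $\gap^\theta$.
\end{remark}

\subsection{Some heuristics behind \eqref{kernel} and \eqref{phase}}
Suppose that a site with gap $\ell$ is resampled at rate $w(\ell)$. A vacancy with gap $\ell$ can also be removed in three steps: create a vacancy at an intermediate point $x$, use it, and remove it. The first two steps are conductances in series, the third turns out to be cheap, and different values of $x$ act in parallel. This suggests the renormalization map
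\[
w\longmapsto\int w(x)\ser w(\ell-x)\,\nu(dx).
\]
If $x$ runs over the whole line, the map sends $v_\alpha$ to $v_{\alpha-1}$, because $\int dy/(2\cosh y)=\pi/2$. On the lattice it has, up to replacing $\rho$ by $q$, the orbit $W_k(\ell)=(q/2)^kV(2^k-\ell)$. This orbit starts from the East kernel and vanishes beyond the combinatorial threshold $2^k$ of \cite{CDG,SE}. On lengths of order $1/q$ the kernel $W_K$ decays like $e^{-K\ell/2^K}$. Each step halves the decay rate, so the value of $K/(q2^K)$ modulo powers of two is never forgotten. This is the phase.

The three-step path is classical \cite{AD,CDG,SE}, and averaging over the intermediate point goes back to \cite{CMRT} and to the flows of \cite[Appendix A.2]{CFM}. Those arguments lose a constant factor at each step. Here the losses must be summable over all $K$ steps, in both directions. For the lower bound we select a class of flips on which the paths essentially do not overlap (Section \ref{S4}). The limit form is then an almost increasing limit, as in analysis on fractals \cite{Ki}. For the upper bound we derive a closed recursive inequality for the true rates (Section \ref{S3}) and solve it with a barrier (Section \ref{S5}). A short time expansion turns this scalar information into convergence of the Dirichlet forms (Section \ref{S6}).

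\section{Preliminary results on hitting times}\label{S3}
Let $\cK_\ell=H_{\ell-1}+\1_{\{g_\ell=1\}}$, acting on functions of $\eta\cap[1,\ell-1]$. Then $-\cK_\ell$ generates the process killed at $\tau_\ell$. Let $r(\ell)$ be the smallest eigenvalue of $\cK_\ell$, and let $\phi_\ell>0$ be its eigenfunction, normalized by $\phi_\ell(\emptyset)=1$. Thus $r(1)=1$ and $r(2)=1-\sqrt p$.

\begin{lemma}\label{spec}
The function $r$ is non-increasing, $\phi_\ell\le1$, and $\trel(\ell)=1/r(\ell)$. The functions $S_\ell=\phi_\ell\cdot(\1_{\ell\in\eta}-q)$, $\ell\le N$, are orthogonal eigenfunctions of $H_N$ with eigenvalues $r(\ell)$.
\end{lemma}
\begin{proof}
As $t\to\infty$, $e^{r(\ell)t}\P_\eta(\tau_\ell>t)$ converges to a positive multiple of $\phi_\ell(\eta)$. The basic coupling therefore gives $\phi_\ell\le1$. Since $\tau_{\ell+1}\ge\tau_\ell$ under $\P_\emptyset$, $r$ is non-increasing. The functions of mean zero on $[1,N]$ are the orthogonal sum over $\ell\le N$ of the spaces $\{F\cdot(\1_{\ell\in\eta}-q)\}$, with $F$ a function of $\eta\cap[1,\ell-1]$. On the $\ell$-th space $H_N$ acts as $F\mapsto\cK_\ell F$.
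\end{proof}

The next crossing estimate, in the spirit of \cite{LZ}, is uniform in the boundary condition. By Section \ref{graphical} it applies to any interval $(y,y+\ell]$, conditionally on the history of $[1,y]$.

\begin{lemma}\label{cross}
Replace the frozen vacancy at the origin by any deterministic piecewise constant trajectory, and start from $\mu$. Let $E_s$ be the event that $[1,\ell-1]$ is clean at time $s$. Then
\begin{gather}
\P(\tau_\ell\le t,\,E_0)+\P(\tau_\ell\le t,\,E_t)\le2t\,r(\ell),\label{cross1}\\
\P(\tau_\ell\le t\mid E_0)\le p^{-\ell}\min\big\{2t\,r(\ell),\ t\,r(\ell)+q\ell,\ 4t^2r(\lfloor\ell/2\rfloor)^2\big\},\label{cross2}
\end{gather}
where the last bound requires $\ell\ge2$.
\end{lemma}
\begin{proof}
At time $s$ the killed process has a symmetric generator $-\cK(s)$ with $0\le\cK(s)\le\cK_\ell$. Let $\phi=\phi_\ell$, solve $\dot u_s=-\cK(s)u_s$ with $u_0=\phi$, and put $\delta=\|\phi\|^2-\langle\phi,u_t\rangle$. Then
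\[
\delta=\int_0^t\langle\phi,\cK(s)u_s\rangle ds\le\frac{t\,r(\ell)}2+\frac12\int_0^t\langle u_s,\cK(s)u_s\rangle ds
=\frac{t\,r(\ell)}2+\frac{\|\phi\|^2-\|u_t\|^2}4\le\frac{t\,r(\ell)+\delta}2 .
\]
So $\delta\le t\,r(\ell)$. By stationarity,
\[
2\delta=\E\big[(\phi(\eta(0))-\phi(\eta(t)))^2;\tau_\ell>t\big]+\E\big[\phi(\eta(0))^2+\phi(\eta(t))^2;\tau_\ell\le t\big].
\]
This gives \eqref{cross1} and the first bound in \eqref{cross2}. The second follows from $\P(\tau_\ell\le t,E_t)\ge\P(\tau_\ell\le t,E_0)-q\ell$. For the third, note that $\tau_{\lfloor\ell/2\rfloor}\le\tau_\ell$ on $E_0$, and apply the first bound to the two halves in turn.
\end{proof}

\begin{proposition}\label{rec}
Let $1\le m<\ell/2$. With an absolute constant $C$,
\begin{gather}
p^\ell r(\ell)\le(1+q\ell)\,q\!\!\sum_{m<x<\ell-m}\!\!r(x)\ser r(\ell-x)+Cq\ell\,r(\ell-m)+C(q\ell)^2r(m+1),\label{rec1}\\
\P_\emptyset(\tau_\ell\le t)\le Cp^{-2\ell}\,q\ell\,t\,\big[r(\ell-m)+t\,r(m)^2\big].\label{rec2}
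\end{gather}
\end{proposition}
\begin{proof}
An \emph{excursion} starts when a vacancy is created at $1$ while $[1,m]$ is clean. It ends, after a time $\sigma$, when $[1,m]$ is clean again. Let $\xi$ and $\xi'$ be the configurations in $(m,\ell)$ at its start and at its end. Let $\bN$ be $qp^m$ times the law of an excursion with $\xi\sim\mu$. Since $qp^m$ is the stationary rate of excursions, $\bN[\sigma]=1-p^m\le qm$. Put $A=\{\tau_{m+1}\le\sigma\}$ and $R=\{\tau_\ell\le\sigma\}$.

Condition on the history of $[1,m]$ and on the clock at $m+1$; these determine $\sigma$ and $A$. Then $\xi'\sim\mu$. The final state of a site is either its initial state or its last legal coin. Hence $i$ given sites all belong to $\xi\cup\xi'$ with conditional probability at most $(2q)^i$.

For $m<x<\ell$ we have
\[
\bN\big(\xi\cap(m,x)=\emptyset,\ \tau_x\le\sigma\big)\le qp^{x-1}\,\P_{\{1\}}\big(\tau_x\text{ occurs before $[1,x-1]$ is clean}\big)\le r(x).
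\]
Indeed, by the Dirichlet principle the middle term is the minimum of $\langle h,\cK_xh\rangle$ over $h$ with $h(\emptyset)=1$, and we may take $h=\phi_x$. The initial state of $x$ and its coins are independent of this event. Therefore
\begin{equation}\label{N1}
\bN(A)\le r(m+1),\qquad\bN(\xi=\emptyset,\,x\in\xi')\le q\,r(x),\qquad\bN(\xi=\{x\},\,\xi'=\emptyset)\le q\,r(x).
\end{equation}
Next apply \eqref{cross1}, with $t=\sigma$, to $(m,\ell]$ and to $(x,\ell]$. In the second case there is an extra factor $2q$ for the event $x\in\xi\cup\xi'$. We get
\begin{equation}\label{N2}
\begin{split}
\bN(R,\xi=\emptyset)+\bN(R,\xi'=\emptyset)&\le2qm\,r(\ell-m),\\
\bN(R,\xi=\{x\})+\bN(R,\xi'=\{x\})&\le4q^2m\,r(\ell-x).
\end{split}
\end{equation}

\emph{Proof of \eqref{rec1}.} Let $\beta_x=r(x)/(r(x)+r(\ell-x))$ for $m<x<\ell-m$, and $\beta_x=0$ for $x\ge\ell-m$. For $\xi\subset(m,\ell)$ put $\Phi(\emptyset)=1$, and $\Phi(\xi)=\beta_x\phi_{\ell-x}((\xi\setminus x)-x)$ if $\min\xi=x$. Then $0\le\Phi\le1$. Let $\cK'$ be the analogue of $\cK_\ell$ on $(m,\ell)$ with the site $m+1$ blocked. Under $\cK'$ the first vacancy never moves, so
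\[
Q:=\langle\Phi,\cK'\Phi\rangle\le q\sum_x\beta_x^2\,r(\ell-x).
\]
Let $h$ equal $\Phi$ when $[1,m]$ is clean, and solve $\cK_\ell h=0$ on all other configurations. Since $h(\emptyset)=1$,
\[
p^\ell r(\ell)\le\langle h,\cK_\ell h\rangle=p^mQ+\bN\big[\Phi(\xi)^2-\Phi(\xi)\Phi(\xi')\1_{R^c}\big].
\]
The event $A^c$ contributes $\bN[\langle\Phi,(1-e^{-\sigma\cK'})\Phi\rangle;A^c]\le qmQ$ to the last term. The event $A$ contributes
\[
\tfrac12\bN\big[(\Phi(\xi)-\Phi(\xi'))^2;A\cap R^c\big]+\tfrac12\bN\big[\Phi(\xi)^2+\Phi(\xi')^2;A\cap R\big].
\]
Here the case $|\xi\cup\xi'|\ge2$ costs at most $C(q\ell)^2r(m+1)$. In the remaining case the first term is at most $q\sum_{m<x<\ell}(1-\beta_x)^2r(x)$ by \eqref{N1}, and the second is at most $qm\,r(\ell-m)+2(q\ell)^2r(m+1)$ by \eqref{N2}. Summing these bounds and using \eqref{series} gives \eqref{rec1}.

\emph{Proof of \eqref{rec2}.} The expected number of excursions which start from $\xi=\emptyset$ before time $t$ and lie in an event $E$ is at most $tp^{-\ell}\bN(\xi=\emptyset,E)$. If $\tau_\ell\le t$, there are two possibilities. Either one of these excursions lies in $R$, or the first one with $\xi'\ne\emptyset$ is followed within time $t$ by a legal ring at $\ell$. In the second case we apply \eqref{cross2} to $(\max\xi',\ell]$. By \eqref{N1} and \eqref{N2},
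\[
\P_\emptyset(\tau_\ell\le t)\le tp^{-\ell}\Big[2qm\,r(\ell-m)+q\sum_{m<x<\ell}r(x)\min\{1,2p^{-\ell}t\,r(\ell-x)\}\Big].
\]
Splitting the sum at $x=\ell-m$ gives \eqref{rec2}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S4}
\subsection{Admissible flips}
Let $x\in\eta$ have gap $\ell$. Let $g^-$ be the gap of the vacancy $x-\ell$, and let $g^+$ be the gap of the vacancy following $x$. We set $g^-=\infty$ if $x-\ell=0$, and $g^+=\infty$ if $x=\max\eta$. The pair $(\eta,x)$ is \emph{admissible} if $\min(g^-,g^+)\ge\frac23\ell$. Let $\cA_w$ be the form \eqref{form} with the sum restricted to admissible pairs. For $d\ge0$ define
\[
R_dw(\ell)=\int_{|a-\ell/2|\le\min(\ell/10,\,d/2)}w(a)\ser w(\ell-a)\,\nu(da).
\]

\begin{lemma}\label{bisect}
We have $\cA_{R_dw}\le(1+\sqrt\e)^2\cA_w$, where $\e=2d$ in the continuum and $\e=\rho(2d+1)$ on the lattice.
\end{lemma}
\begin{proof}
Let $(\eta,z)$ be admissible with gap $\ell$. Take $a$ in the range of integration, and put $b=\ell-a$, $x=z-b$ and $\zeta=\eta\cup x$. Then $\nabla_zf(\eta)=-\nabla_xf(\zeta)+\nabla_zf(\zeta)+\nabla_xf(\zeta\setminus z)$. By the Cauchy--Schwarz inequality,
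\[
\frac{w(a)\ser w(b)}{1+\sqrt\e}(\nabla_zf(\eta))^2\le w(a)(\nabla_xf(\zeta))^2+w(b)(\nabla_zf(\zeta))^2+\frac{w(a)}{\sqrt\e}(\nabla_xf(\zeta\setminus z))^2 .
\]
Since $a,b\in[\frac25\ell,\frac35\ell]$, the three pairs on the right are admissible. Since $\frac35<\frac23$, the first has $g^+<g^-$ and the second has $g^-<g^+$. So no pair can play both of these roles, and in either role it determines $(\eta,z,x)$. We now integrate over $(\eta,z,x)$ and use \eqref{mecke}. The first two terms together give at most $\cA_w(f)$. Given the third pair, $z$ ranges over a set of $\nu$-measure at most $\e$, because $|a-b|\le d$. So the third term gives at most $\sqrt\e\,\cA_w(f)$.
\end{proof}

\subsection{The limit form}
For the rest of this section we work in the continuum, on $(0,L]$. Fix $\theta$ and put
\[
w_j=v_{\theta+j},\qquad\lambda_j=2^{\theta+j},\qquad\ell_j=j/\lambda_j,\qquad I_j=[0.9\,\ell_j,\,1.1\,\ell_j],\qquad\bar w=\max_{j\ge0}w_j .
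\]
We have $w_{j-1}(2\ell)=\frac\pi{2\lambda_j}w_j(\ell)$. For large $j$ it follows that
\begin{equation}\label{owner}
\bar w(\ell)=w_j(\ell)\quad\text{if}\quad\log(4\lambda_j/\pi)\le\lambda_j\ell\le2\log(2\lambda_j/\pi).
\end{equation}
Consequently, for fixed $s>1$ and $\ell\downarrow0$,
\begin{equation}\label{reg}
\bar w(2\ell)=\ell^{1+o(1)}\bar w(\ell),\qquad\ell^{2\log s+o(1)}\le\bar w(s\ell)/\bar w(\ell)\le\ell^{\log s+o(1)} .
\end{equation}

\begin{lemma}\label{mono}
For $f\in L^2(\Pi)$ the limit $\cE^\theta(f)=\lim_j\cA_{w_j}(f)\in[0,\infty]$ exists, and $\cA_{w_j}\le(1+Ce^{-cj})\cE^\theta$. The form $\cE^\theta$ is closed. If $\cE^\theta(f)<\infty$, then $\cA_{w_j\1_{I_j^c}}(f)\to0$.
\end{lemma}
\begin{proof}
Let $Y$ have density $e^y/(\pi\cosh^2y)$. An integration by parts gives $\E Y=1$. Fix $J$ and $\beta\in\{0,J^{-3/2}\}$, and for $j\le J$ put
\[
\chi_j(\ell)=1+\beta\big[(\lambda_j\ell-j)^2+(J-j)\var Y\big].
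\]
Then $\E\chi_j(\ell/2+Y/\lambda_j)=\chi_{j-1}(\ell)$. Take $d=\ell_j$. If $\ell\ge\ell_j$, the substitution $a=\ell/2+y/\lambda_j$ and the Cauchy--Schwarz inequality give
\begin{align*}
R_d(w_j/\chi_j)(\ell)&\ge w_{j-1}(\ell)\,\frac2\pi\int_{|y|\le j/10}\frac{dy}{e^y\chi_j(\frac\ell2+\frac y{\lambda_j})+e^{-y}\chi_j(\frac\ell2-\frac y{\lambda_j})}\\
&\ge\Big(\int_{|y|\le j/10}\frac{dy}{\pi\cosh y}\Big)^2\,\frac{w_{j-1}(\ell)}{\chi_{j-1}(\ell)} .
\end{align*}
If $\ell<\ell_j$, then $w_{j-1}(\ell)\le C(\sqrt e/2)^jw_j(\ell)$ and $\chi_j(\ell)\le Cj$. So Lemma \ref{bisect} yields
\begin{equation}\label{step}
\cA_{w_{j-1}/\chi_{j-1}}\le(1+Ce^{-cj})\,\cA_{w_j/\chi_j}.
\end{equation}
The case $\beta=0$ gives the first assertion. It also shows that $\cE^\theta=\sup_j\cA_{w_j}/(1+Ce^{-cj})$ is lower semicontinuous, hence closed.

Now take $\beta=J^{-3/2}$. Then $1/\chi_J\le\1_{I_J}+100J^{-1/2}$, while $\chi_j\to1$ pointwise for fixed $j$ as $J\to\infty$. If $\cE^\theta(f)<\infty$, iterating \eqref{step} and using Fatou's lemma gives $\cA_{w_j}(f)\le(1+Ce^{-cj})\liminf_J\cA_{w_J\1_{I_J}}(f)$. Letting $j\to\infty$ proves the last assertion.
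\end{proof}

\subsection{The other flips}
Given $f$, define measures $F$ and $F^{\rm a}$ on $(0,L]$ by $\cE_w(f)=\int w\,dF$ and $\cA_w(f)=\int w\,dF^{\rm a}$, and let $F^{\rm n}=F-F^{\rm a}$.

\begin{lemma}\label{nonadm}
Let $f$ be bounded with $\cE^\theta(f)<\infty$. Then $\int\bar w\,dF^{\rm n}<\infty$, and $\int\ell^\delta\bar w(\ell)\,dF<\infty$ for all $\delta>0$. Moreover
\begin{equation}\label{conc}
\lim_j\int_{I_j}w_j\,dF=\cE^\theta(f),\qquad\lim_j\int_{I_j^c}w_j\,dF=0 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{owner} and Lemma \ref{mono}, $\int\ell^\delta\bar w\,dF^{\rm a}<\infty$. Let $(\eta,x)$ be a non-admissible pair with gap $\ell$, and let $y$ and $z$ be the left and right neighbours of $x$. One of $g^+,g^-$ equals some $b<\frac23\ell$. In these two cases we write, respectively,
\begin{align*}
\nabla_xf(\eta)&=\nabla_zf(\eta)+\nabla_xf(\eta\setminus z)-\nabla_zf(\eta\setminus x)&&\text{(gaps $b,\ \ell,\ \ell+b$)},\\
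\nabla_xf(\eta)&=\nabla_yf(\eta)+\nabla_xf(\eta\setminus y)-\nabla_yf(\eta\setminus x)&&\text{(gaps $b,\ \ell+b,\ b$)}.
\end{align*}
A given pair occurs at most twice as a first term. In the other terms we integrate out the missing vacancy by \eqref{mecke}. It ranges over an interval no longer than the gap of the resulting pair, except in the very last term, where we bound the length by $L$. Since $\bar w$ decreases, \eqref{reg} gives
\[
\int\bar w\,dF^{\rm n}\le C\int\big[\bar w(\tfrac32\ell)+\ell\,\bar w(\tfrac35\ell)\big]dF\le C\int\ell^{1/6}\bar w\,dF
\le C\int\ell^{1/6}\bar w\,dF^{\rm a}+\frac12\int\bar w\,dF^{\rm n}+C\|f\|_\infty^2 .
\]
The same inequalities hold if all integrals are restricted to configurations whose gaps all exceed some $\e>0$, because this class is stable under the removal of vacancies. The restricted integrals are finite. We may therefore absorb the term with the factor $\frac12$ and let $\e\downarrow0$. This proves the first two claims. Finally $\int w_j\,dF^{\rm n}\to0$ by dominated convergence, so \eqref{conc} follows from Lemma \ref{mono}.
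\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
It suffices to work on $(0,L]$. For $j\ge i$ we have $\cE_{w_j}\ge\cA_{w_i}/(1+Ce^{-ci})$, and $\cA_{w_i}$ is weakly lower semicontinuous. This gives the first condition of (B3) for $\cE_{w_j}\to\cE^\theta$. The second holds for bounded $f$ with $f_j=f$, by \eqref{conc}. It extends to all $f$ by truncation, which does not increase $\cE^\theta$, and a diagonal argument. The domain of $\cE^\theta$ is dense; this is shown in Section \ref{S6fdd}, without using the present theorem. So (B3) applies, and the limit semigroup is Markov as a strong limit of Markov semigroups.
\end{proof}

\section{Sharp bounds on the effective rates}\label{S5}
From now on $q\downarrow0$ with phase $\theta$, so that $K/(q2^K)\to2^\theta$. To a level $k\le K$ we associate
\[
j=K-k,\qquad n=n_k=\min(j,k).
\]
In this section $o(1)$ and $\sim$ refer to $n\to\infty$, uniformly in $q$. For $k\ge1$ we have $c\,2^{-j}\le q2^k/k\le C(j+1)2^{-j}$.

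\subsection{The lattice orbit}
Set $V(z)=V(\lfloor z\rfloor)$ for real $z\ge0$, and $V(z)=0$ for $z<0$. Put
\[
W_k(\ell)=(q/2)^kV(2^k-\ell),\qquad W_k^\circ(\ell)=W_k(\ell)\1_{\ell<2^k},\qquad\sigma_k(\ell)=\frac k{2^k-\ell}.
\]
These kernels are non-increasing in $\ell$. By \eqref{Vdef}, for integer $\ell$,
\begin{equation}\label{W0}
W_{k+1}(\ell)=q\sum_{x\in\mathbb Z}W_k(x)\ser W_k(\ell-x)\asymp q\sum_{x\ge\ell/2}W_k(x).
\end{equation}
By Lemma \ref{V}, for $0\le\ell\le\ell'\le2^k(1-k^{-2})$,
\begin{equation}\label{W1}
\log\frac{W_k(\ell)}{W_k(\ell')}=(1+o(1))\int_\ell^{\ell'}\!\sigma_k+o(1),\qquad W_{k+1}(2\ell)\sim\frac{\pi q}{2\sigma_k(\ell)}W_k(\ell).
\end{equation}
The excluded interval has length $o(2^k/k)$, and on it monotonicity will suffice. In particular, using $\sigma_{k-1}\ge(2-o(1))\sigma_k$ for the second line,
\begin{align}
W_k(\ell+h)&\le Ce^{-ckh/2^k}W_k^\circ(\ell)&&(\ell\ge0,\ h>0),\label{W2}\\
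\log\frac{W_{k-1}(\ell)}{W_{k-1}(\ell')}&\ge1.9\log\frac{W_k(\ell)}{W_k(\ell')}-o(1)&&(0\le\ell\le\ell'\le2^{k-1}).\label{W3}
\end{align}
Recall that $\G=W_K(0)/w_0(0)$. For fixed $j$, \eqref{W1} gives
\begin{equation}\label{Wlim}
\lim_{q\downarrow0}W_{K-j}(\ell/q)/\G=w_j(\ell),\qquad\text{locally uniformly in }\ell\ge0 .
\end{equation}

We linearize \eqref{W0} as follows. Given $k$ and an integer $\ell$, let
\[
\kappa(x)=\frac{W_k(\ell-x)}{W_k(x)+W_k(\ell-x)},\qquad\cT g=2q\sum_{x\in\mathbb Z}\kappa(x)^2g(x).
\]
If the denominator vanishes, we set $\kappa(x)=0,\frac12,1$ for $x<\ell/2$, $x=\ell/2$, $x>\ell/2$ respectively. Then $\kappa(\ell-x)=1-\kappa(x)$ and $\cT W_k=W_{k+1}(\ell)$. For $B\ge1$, a small $\gamma>0$, and $c_0$ as in Lemma \ref{V}(iii), define
\[
h_k(\ell)=1+Be^{-\gamma j}+B\Big(\frac{(2^k-\ell)_+}{2^k(k+1)^{c_0}}\Big)^\gamma .
\]
We have $1\le h_k\le3B$ on $[0,\infty)$, and $h_{K-j}\to1+Be^{-\gamma j}$ there as $q\downarrow0$. Lemma \ref{V}(iii) and Jensen's inequality show that, for large $n$,
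\begin{equation}\label{margin}
\cT(h_kW_k)\le h_{k+1}W_{k+1}(\ell)-c_\gamma B\big[e^{-\gamma j}W_{k+1}(\ell)+e^{-\gamma n}W^\circ_{k+1}(\ell)\big].
\end{equation}
Indeed, the second term of $h_k$ grows by the factor $e^\gamma$ from one level to the next. The average of the third term is at most $1-c\gamma/k$ times the third term of $h_{k+1}(\ell)$. If $\ell<2^{k+1}$, the latter is at least $cB2^{-\gamma k}k^{-c_0\gamma}\ge Bke^{-\gamma k}$.

\subsection{Lower bound on the Dirichlet form}
\begin{proposition}\label{lower}
If $\gamma$ is small, there are $n_1$ and $C$ such that, for all $B\ge1$, all small $q$, all $N$ and all $k$ with $n_k\ge n_1$,
\[
\cA_{W_k/h_k}\le(1+C/B+C\sqrt q)\,\cD\qquad\text{on }[1,N].
\]
\end{proposition}
\begin{proof}
Write $u_k=W_k/h_k$. We first show that $\cA_{u_{k+1}}\le\cA_{u_k}$ for large $n$. Take $d=j2^k/k$, so that $\e\le Cj^22^{-j}$ in Lemma \ref{bisect}.

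Suppose that $n2^k/(10k)\le\ell\le2^{k+1}$. By \eqref{W0} and \eqref{W2}, the terms of \eqref{W0} omitted by $R_d$ add up to at most $Ce^{-cn}W^\circ_{k+1}(\ell)$. Note that $(W_k(x)\ser W_k(\ell-x))^2/W_k(x)=\kappa(x)^2W_k(x)$. Hence the Cauchy--Schwarz inequality and \eqref{margin} give, for $\gamma<c$,
\[
R_du_k(\ell)\ge\frac{(W_{k+1}(\ell)-Ce^{-cn}W^\circ_{k+1}(\ell))^2}{\cT(h_kW_k)}\ge(1+c'e^{-\gamma j})\,u_{k+1}(\ell).
\]
For smaller $\ell$, \eqref{W1} gives $W_{k+1}(\ell)\le Cj2^{-j}W_k(0)\le Cj2^{-j}e^{n/8}W_k(\ell)$. Also $h_k(\ell)\le Ch_{k+1}(\ell)$, so $u_{k+1}(\ell)\le e^{-j/2}u_k(\ell)$. By Lemma \ref{bisect},
\[
\cA_{u_{k+1}}\le\Big[\frac{(1+\sqrt\e)^2}{1+c'e^{-\gamma j}}+e^{-j/2}\Big]\cA_{u_k}\le\cA_{u_k}
\]
for $n\ge n_1$, where $n_1$ does not depend on $B$.

It remains to treat $k=n_1$, for which $u_k\le(q/2)^k\1_{\{2^k\}}+(C/B)q^k\1_{[1,2^k)}$. Applying Lemma \ref{bisect} $k$ times with $d=0$ bounds the form of the first kernel by $(1+C\sqrt q)\cD$. For the second, apply the Poincar\'e inequality on $(y,y+\ell]$ to each vacancy $y$. By (B1) this gives $q^k\cE_{\1_{\{\ell\}}}\le C\cD$ for $\ell\le2^k$.
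\end{proof}

\subsection{Upper bound on the rates}
\begin{proposition}\label{upper}
For small $q$ and all $\ell\le c/q$ we have $r(\ell)\le C\max_{0\le k\le K}W_k(\ell)$. Moreover, for every large $j$,
\[
\limsup_{q\downarrow0}\ \max_{\ell:\,q\ell\in I_j}\ r(\ell)/W_{K-j}(\ell)\le1+Ce^{-cj}.
\]
\end{proposition}
\begin{proof}
We construct a supersolution of \eqref{rec1}. The sum $\sum_kh_kW_k$ is not enough, because the renormalization map is superadditive near the points where two consecutive kernels cross. We therefore add a correction at each crossing.

\smallskip
\emph{Step 1: the crossings.} For $n_k\ge n_0$, a large constant, let $b_k$ be the largest integer $\ell\le2^{k-1}$ with $W_{k-1}(\ell)\ge W_k(\ell)$. Put
\[
D_k(\ell)=\log\frac{W_k(b_k)}{W_k(\ell)},\qquad\omega_k=\Big(\frac{2^{k-1}-b_k}{2^k-b_k}\Big)^{1/2}\in[0,2^{-1/2}].
\]
By \eqref{W1}, $\log(W_{k-1}(0)/W_k(0))\sim j\log2$. Together with \eqref{W1} and \eqref{W3}, this gives $b_k\asymp n2^k/k$ and
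\begin{equation}\label{C1}
W_{k-1}\le2e^{-0.9D_k}W_k\ \text{ on }(b_k,\infty),\qquad W_k\le2e^{0.9D_k}W_{k-1}\ \text{ on }[0,b_k].
\end{equation}
We claim that
\begin{equation}\label{C2}
b_{k+1}\ge2b_k-2(\omega_k+o(1))/\sigma_k(b_k).
\end{equation}
Fix $\e>0$, and let $\ell=\lfloor b_k-(\omega_k+\e)/\sigma_k(b_k)\rfloor$ and $\varrho=\sigma_{k-1}(\ell)/\sigma_k(\ell)$. Then $1/\varrho=\omega_k^2+o(1)$. By \eqref{W1},
\[
\log\frac{W_k(2\ell)}{W_{k+1}(2\ell)}=\log\frac{W_{k-1}(\ell)}{W_k(\ell)}-\log\varrho+o(1)\ge(\varrho-1)(\omega_k+\e-o(1))-\log\varrho .
\]
This is positive for large $n$, because $\log\varrho\le(\varrho-1)/\sqrt\varrho$. So $b_{k+1}\ge2\ell$, which proves \eqref{C2}.

It follows that $D_{k+1}(2b_k)\le\omega_k+o(1)$. By the second relation in \eqref{W1},
\begin{equation}\label{C3}
D_{k+1}(2\ell)\le D_k(\ell)+\omega_k+\log\frac{2^k-b_k}{2^k-\ell}+o(1),\qquad0\le\ell\le\tfrac34\,2^k .
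\end{equation}
It also follows that $b_{k+1}\ge1.9\,b_k$. Moreover, \eqref{W2} and \eqref{C1} give
\begin{equation}\label{C4}
W_{k-1}\le e^{-cn}W_k\ \text{ on }[1.5\,b_k,\infty),\qquad W_k\le e^{-cn}W_{k-1}\ \text{ on }[0,0.7\,b_k],
\end{equation}
and $|D_k|\ge cn$ on both intervals. In particular, at any given $\ell$ the terms $W_k(\ell)$ decay geometrically away from the largest one.

\smallskip
\emph{Step 2: the barrier.} Let $s=3/7$, let $M\ge1$, and put
\[
G_k=Me^{-sD_k}W_k^\circ,\qquad\bar r=\sum_{i=0}^{K-n_0-2}h_iW_i+B\sum_{i=n_0}^{K-n_0-2}G_i .
\]
By \eqref{C1} and \eqref{C4}, $\bar r\le CBM\max_{i\le K-n_0-2}W_i$. We prove $r(\ell)\le\bar r(\ell)$ for $\ell\le c/q$ by induction on $\ell$. The constants are chosen in this order: $\tau$ small, $D$ large, $M$ large, $\gamma$ small, $n_1$ large, $B$ large.

First let $\ell\le2^{n_1+1}$. If $2^{k-1}<\ell<2^k$, then (B1) gives $r(\ell)\le h_kW_k(\ell)$ for large $B$. If $\ell=2^k$, then \eqref{rec1} with $m=\lfloor\ell/3\rfloor$, (B1) and the value of $r(2)$ give inductively $r(2^k)\le(1+C_kq)(q/2)^k$. This suffices, because $e^{-\gamma K}\gg q$.

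Every other $\ell\le c/q$ satisfies
\begin{equation}\label{zone}
D_k(\ell/2)>D\ge D_{k+1}(\ell/2)
\end{equation}
for some $k$ with $n=n_k\ge n_1$. Fix such $\ell$ and $k$. Then $b_k<\ell/2\le(1+o(1))b_{k+1}$, so $\ell\asymp n2^k/k$ and $q\ell\le Cj^22^{-j}$. By \eqref{C3}, $D_{k+2}(\ell)\le D+1$, and therefore
\begin{equation}\label{C5}
W_{k+2}(\ell)\le(C/M)\,G_{k+2}(\ell).
\end{equation}
Call a quantity \emph{negligible} if it is bounded by
\[
B\big[C_Me^{-cj}W_{k+1}+C_Me^{-cn}W^\circ_{k+1}+(C/M+o(1))(G_{k+1}+G_{k+2})\big](\ell),
\]
where $C,c$ do not depend on $M,\gamma,B$, and $C_M$ and $o(1)$ do not depend on $B$.

Modify $\kappa$ by setting it equal to $0$ for $x\le b_k$ and to $1$ for $x\ge\ell-b_k$. Let $\tT$ be the corresponding operator. By \eqref{series} and the induction hypothesis, the main term in \eqref{rec1} satisfies $q\sum_xr(x)\ser r(\ell-x)\le\tT\bar r$. We bound $\tT\bar r$ term by term.

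\smallskip
\emph{Step 3: all terms except $G_k$ and $G_{k+1}$.} By \eqref{W0},
\[
\tT(h_kW_k)\le\cT(h_kW_k)+CB\,W_{k+1}(2\ell-2b_k).
\]
The last term vanishes unless $\ell/2\le\frac342^k$. In that case \eqref{W1} bounds it by $CBe^{-0.8D_k(\ell/2)}W_{k+1}(\ell)$. By \eqref{C3} this is at most $CBG_{k+1}(\ell)/M$, which is negligible.

On $(b_k,\infty)$ the terms of $\bar r$ with $i<k$ add up to at most $CBW_{k-1}\le CBG_k/M$, by \eqref{C4} and \eqref{C1}. Their contribution is thus at most $(CB/M)\tT G_k$, which is negligible by Step 4.

Let $i\ge k$. For $0\le x\le\ell/2$ and $1\le a\le2$, \eqref{W3} implies
\begin{equation}\label{dom}
\kappa(x)^2W_i(x)^a\le CW_i(\ell-x)^a .
\end{equation}
Since $G_i$ is a constant multiple of $(W_i^\circ)^{1+s}$, we obtain from \eqref{W0} that
\begin{equation}\label{crude}
\tT W_i\le CW_{i+1}(\ell),\qquad\tT G_i\le CMe^{-sD_i(\ell/2)}W^\circ_{i+1}(\ell).
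\end{equation}
Here we used that $\tT G_k=0$ when $\ell=2^{k+1}$. By \eqref{crude} and \eqref{C5}, $\tT(h_{k+1}W_{k+1})$ is negligible. By \eqref{crude} and \eqref{C3}, the terms with $i\ge k+2$ contribute at most $CB\sum_{i\ge k+3}(W_i+G_i)(\ell)$. By \eqref{C1} and \eqref{C4} this is at most $CBMe^{-cn}W_{k+2}(\ell)$, which is negligible.

\smallskip
\emph{Step 4: the corrections contract.} We show that, for $i\in\{k,k+1\}$,
\begin{equation}\label{contract}
B\,\tT G_i\le0.995\,B\,G_{i+1}(\ell)+\text{negligible}.
\end{equation}
If $D_k(\ell/2)>\tau n$, then $B\tT G_k$ is negligible by \eqref{crude}. If $D_{k+1}(\ell/2)<-\tau n$, then $D_{k+2}(\ell)\le1-\tau n$ and $\ell<b_{k+2}\le2^{k+1}$. In this case \eqref{crude}, \eqref{C3} and \eqref{C1} give $\tT G_{k+1}\le CG_{k+2}(\ell)\le CMe^{-cn}W^\circ_{k+1}(\ell)$.

So we may assume that $|D_i(\ell/2)|\le\tau n$, and hence $|\ell/2-b_i|\le C\tau b_i$. Put $y=\sigma_i(\ell/2)(x-\ell/2)$. By \eqref{W1}, locally uniformly in $y\ne0$,
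\[
G_i(x)\sim e^{-(1+s)y}G_i(\ell/2),\qquad\kappa(x)=(1+e^{-2y/\beta})^{-1}+o(1).
\]
Here $\beta=1$ if $i=k$, and $\beta=(2^k-\ell/2)_+/(2^{k+1}-\ell/2)=\omega_{k+1}^2+O(\tau)$ if $i=k+1$. For $\beta=0$ the limiting profile is $\1_{y>0}$. The modification of $\kappa$ increases it only where $y\ge0.9D$. By \eqref{dom} and \eqref{W2} the summands are dominated by $Ce^{-c|y|}G_i(\ell/2)$. Using $\int e^{au}\cosh^{-2}u\,du=\pi a/\sin(\pi a/2)$, we find
\[
\tT G_i\le\frac{\pi q\,G_i(\ell/2)}{2\sigma_i(\ell/2)}\Big[\frac{\psi((1+s)\beta)}{1+s}+Ce^{-D}+o(1)\Big],\qquad\psi(t)=\frac{t(2-t)}{\sin(\pi t/2)} .
\]
By \eqref{W1} and \eqref{C3} the prefactor is at most $e^{s\omega_i+C\tau+o(1)}G_{i+1}(\ell)$.

The product formula for the cosine gives $\psi(t)=\prod_{m\ge1}\big(1-\frac{(1-t)^2}{(2m+1)^2}\big)^{-1}$. So $\log\psi$ is a convex function of $(1-t)^2$, and $\log\psi(t)\le(1-t)^2\log(4/\pi)\le(1-t)^2/4$ on $[0,2]$. For $s=\frac37$ and $0\le\omega\le2^{-1/2}$ we have
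\[
\frac{s^2}4+s\omega\le\frac7{20},\qquad\frac{(1-(1+s)\omega^2)^2}4+s\omega\le\frac14-\frac{45}{98}\omega^2+\frac37\omega\le\frac7{20}.
\]
These two inequalities cover $i=k$ and $i=k+1$ respectively. Since $e^{7/20}/(1+s)<0.994$, \eqref{contract} holds if $\tau$ is small and $D$ and $n$ are large.

\smallskip
\emph{Step 5: conclusion.} Take $m=\lfloor\ell/3\rfloor$ in \eqref{rec1}. For fixed $0<a'<a$, \eqref{W0} gives $q\ell\,W_i(a\ell/2)\le CW_{i+1}(a'\ell)$. We use this once for the first error term of \eqref{rec1} and twice for the second. Together they are at most $CBM\max_{i\le K-n_0}W_i(1.1\,\ell)$.

This bound is negligible. For $i\ge k+1$ this follows from \eqref{W2}, \eqref{C4} and \eqref{C5}. For $i\le k$ it follows from \eqref{W2} and $W_i^\circ(\ell)\le CW^\circ_{k+1}(\ell)$; the latter holds by \eqref{W0}, because $W_{i-1}\le CW_k$ on $(b_k,\infty)$. The factor $p^{-\ell}(1+q\ell)$ also has a negligible effect. Altogether,
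\[
r(\ell)\le\cT(h_kW_k)+0.995\,B\,(G_{k+1}+G_{k+2})(\ell)+\text{negligible}.
\]
Take $M$ large, then $\gamma$ smaller than the constant $c$ in the negligible terms, then $n_1$ large. By \eqref{margin} we obtain $r(\ell)\le[h_{k+1}W_{k+1}+BG_{k+1}+BG_{k+2}](\ell)\le\bar r(\ell)$. None of these choices depends on $B$, so the induction is complete and the first assertion follows.

For the second, fix a large $j$ and let $k=K-j$. By \eqref{Wlim} and \eqref{owner}, for small $q$ we have $D_k(\ell)\ge cj$ and $D_{k+1}(\ell)\le-cj$ whenever $q\ell\in I_j$. By \eqref{C1} and \eqref{C4}, $\bar r\le(h_k+Ce^{-cj})W_k$ there.
\end{proof}

\begin{corollary}\label{rates}
Locally uniformly in $\ell\in(0,L]$, $\limsup_{q\downarrow0}r(\lfloor\ell/q\rfloor)/\G\le C\bar w(\ell)$. For $\ell\in I_j$ the right side can be replaced by $(1+Ce^{-cj})w_j(\ell)$. Moreover, for all integers $\ell\ge1$,
\begin{equation}\label{unif}
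r(\ell)\le\G\exp\big(C\log^2(2+1/(q\ell))\big).
\end{equation}
\end{corollary}
\begin{proof}
By \eqref{W1} and \eqref{W2}, $W_{K-j}(\ell)\le\G\exp\big(C(1+j^2)-c\,2^jq\ell/(j+1)\big)$ for $0\le j\le K$. Combine this with Proposition \ref{upper} and \eqref{Wlim}. Beyond $c/q$ use the monotonicity of $r$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S6}
Fix $L$. Let $\e=-\log p\sim q$ and $N=\lfloor L/\e\rfloor$. Given a Poisson configuration, declare $x\in[1,N]$ vacant if the cell $((x-1)\e,x\e]$ contains a point. This maps $\Pi$ to $\mu$, and identifies $L^2(\mu)$ with a subspace of $L^2(\Pi)$. The orthogonal projection $E_q$ onto this subspace tends strongly to the identity. We verify (B3) for the forms $\cE^q(f)=\cD(E_qf)/\G$ and the limit $\cE^\theta$.

We first record how lattice forms with bounded kernels pass to the limit. Let $w$ be bounded and piecewise continuous. By \eqref{mecke}, the lattice form $\cE_{w(q\,\cdot)}(f)$ is the integral of $(f(\eta\cup x)-f(\eta))^2$ against $\Pi(d\eta)\,dx$ and a bounded weight. This weight converges almost everywhere to $w(g_x(\eta))$. The same holds for the admissible and the non-admissible parts separately. This has two consequences.
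\begin{enumerate}[(a)]
\item If $f$ is bounded, the lattice forms of $E_qf$ converge to the corresponding continuum forms of $f$, by dominated convergence.
\item If $f_q\to f$ weakly, the lower limit of the lattice forms of $E_qf_q$ is at least the continuum form of $f$. Indeed, the weighted gradients converge weakly on each set $\{|\eta|\le m\}$.
\end{enumerate}

\subsection{The lower bound}
Let $f_q\to f$ weakly. By Proposition \ref{lower}, \eqref{Wlim} and (b),
\[
(1+C/B)(1+Be^{-\gamma j})\liminf_{q\downarrow0}\cE^q(f_q)\ge\cA_{w_j}(f).
\]
Letting $j\to\infty$ and then $B\to\infty$, we get
\begin{equation}\label{liminf}
\liminf_{q\downarrow0}\cE^q(f_q)\ge\cE^\theta(f).
\end{equation}

\subsection{A short time expansion}
Put $t_j=1/\bar w(0.7\,\ell_j)$. By \eqref{owner}, $t_j=1/w_j(0.7\,\ell_j)$ for large $j$. Note that $e^{-Cj^2}\le t_j\to0$.

\begin{proposition}\label{short}
Let $f$ be bounded with $\cE^\theta(f)<\infty$, and let $f_q=E_qf$. Then
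\[
\limsup_{j\to\infty}\,\limsup_{q\downarrow0}\,\frac1{2t_j}\E\big[\big(f_q(\eta(t_j/\G))-f_q(\eta(0))\big)^2\big]\le\cE^\theta(f).
\]
\end{proposition}
\begin{proof}
Write $t=t_j$, $\eta=\eta(0)$ and $\eta'=\eta(t/\G)$. All limits are taken first in $q$ and then in $j$. By (a), lattice sums become integrals against the measures $F,F^{\rm a},F^{\rm n}$ of Lemma \ref{nonadm}.

Say that $x$ \emph{rings} if $\tau_x\le t/\G$. Condition on $\eta$ and on the history of $[1,x-g_x(\eta)]$. By \eqref{cross2} and Corollary \ref{rates}, $x$ then rings with probability at most $u(qg_x(\eta))$, where
\[
u(\ell)=\min\{1,Ct\,\bar w(\ell)\}.
\]
If $x\notin\eta$, then $x\in\eta'$ with conditional probability at most $q\,u(qg_x(\eta))$. By \eqref{reg} and Lemma \ref{nonadm},
\begin{equation}\label{ubound}
\int_0^Lu(\ell)\,d\ell\le C\ell_j,\qquad\int u\,dF\le Ct\,\ell_j^{-1/2}\int\ell^{1/2}\bar w\,dF=O(t\,\ell_j^{-1/2}).
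\end{equation}
The event $|\eta|>j^3$ has probability $o(t)$. As $f$ is bounded, we may discard it whenever convenient.

Let $U=f_q(\eta)-f_q(\eta\cap\eta')$ and $U'=f_q(\eta')-f_q(\eta\cap\eta')$. By reversibility $(U,U')$ is exchangeable. Also $2|UU'|\le U^2\1_{U'\ne0}+U'^2\1_{U\ne0}$. Hence
\begin{equation}\label{UU}
\tfrac12\E(U-U')^2\le\E U^2+\E[U^2;\,\eta'\not\subset\eta].
\end{equation}
Let $x_1>x_2>\cdots$ be the points of $\eta\setminus\eta'$. Then $U=\sum_iU_i$, where $U_i=\nabla_{x_i}f_q(\eta\setminus\{x_1,\dots,x_{i-1}\})$, and $U_i=0$ if $x_i$ does not exist.

\smallskip
\emph{Several deaths.} We have $(U-U_1)^2\le\sum_{i\ge2}2^{i-1}U_i^2$. Put $\Delta=\{x_1,\dots,x_{i-1}\}$ and $\zeta=\eta\setminus\Delta$. Conditioning from left to right, we bound $\E[(U-U_1)^2;|\eta|\le j^3]$ by
\[
\sum_{|\zeta|\le j^3}\mu(\zeta)\sum_{x\in\zeta}u(qg_x(\zeta))(\nabla_xf_q(\zeta))^2\sum_{\emptyset\ne\Delta\subset(x,N]\setminus\zeta}\ \prod_{z\in\Delta}2\rho\,u(qg_z(\zeta\cup\Delta)).
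\]
Once the term $\Delta=\emptyset$ is added, the inner sum factorizes over the intervals cut out by $\zeta$, and each factor is bounded by a geometric series. So the inner sum is at most $(1-C\ell_j)^{-j^3}-1\le Cj^3\ell_j$. By \eqref{ubound}, $\E(U-U_1)^2=o(t)$.

\smallskip
\emph{One death.} We have $\E U_1^2\le\E\sum_{x\in\eta}P(\eta,x)(\nabla_xf_q(\eta))^2$, where $P(\eta,x)$ is the probability that $x$ rings given $\eta$. We split the sum according to $\ell=qg_x(\eta)$.
\begin{enumerate}[(i)]
\item $\ell\in I_j$. Here $t\,w_j(\ell)\ge e^{-0.4j}\gg\ell$. The second bound in \eqref{cross2} and Corollary \ref{rates} give $P\le(1+o(1))\,t\,w_j(\ell)$. By \eqref{conc} the contribution is at most $t\,(\cE^\theta(f)+o(1))$.
\item $\ell\le0.6\,\ell_j$. By \eqref{reg}, $P\le1\le t\,\bar w(\frac76\ell)\le t\,\ell^{1/10}\bar w(\ell)$. The contribution is $o(t)$ by Lemma \ref{nonadm}.
\item $\ell\in[0.6\,\ell_j,1.75\,\ell_j]\setminus I_j$. Here $P\le Ct\sum_{|i-j|\le1}w_i(\ell)\1_{\ell\notin I_i}$. The contribution is $o(t)$ by \eqref{conc}.
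\item $\ell\ge1.75\,\ell_j$, so that $t\le1/\bar w(0.4\,\ell)$. We always have $P\le Ct\,\bar w(\ell)$. If the pair is admissible, we distinguish whether or not the vacancy preceding $x$ rings. If it does not, \eqref{rec2} applies with $m=\lfloor0.49\,\ell/q\rfloor$. Therefore
\[
P\le u(\tfrac23\ell)\,u(\ell)+Ct\,\ell\,\big[\bar w(0.51\,\ell)+t\,\bar w(0.49\,\ell)^2\big]\le Ct\,\ell^{1/60}\bar w(\ell),
\]
where the last step uses \eqref{reg}. By Lemma \ref{nonadm}, $P/t$ is thus bounded by an integrable function independent of $j$. The third bound in \eqref{cross2} gives $P/t\le Ct\,\bar w(\ell/2)^2$, which tends to zero for each $\ell$. The contribution is $o(t)$ by dominated convergence.
\end{enumerate}
Thus $\E U_1^2\le t\,(\cE^\theta(f)+o(1))$.

\smallskip
\emph{A death and a birth.} In $\E[U_1^2;\eta'\not\subset\eta]$ only case (i) needs further attention. A birth inside the gap of $x$ has probability at most $\ell=o(t\,w_j(\ell))$. By conditioning from left to right, the probability that $x$ rings and that a birth occurs elsewhere is at most $Cj^3\ell_j\,u(\ell)=o(t\,w_j(\ell))$. So $\E[U_1^2;\eta'\not\subset\eta]=o(t)$, and \eqref{UU} concludes the proof.
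\end{proof}

\subsection{Finite dimensional distributions}\label{S6fdd}
Let $H=H_N/\G$, let $f$ be bounded, and put $f_q=E_qf$ and $t=t_j$.

We first show that the domain of $\cE^\theta$ is dense. By reversibility and the first bound in \eqref{ubound}, $\P(\eta(t/\G)\ne\eta(0))\le C\ell_j$ for small $q$. Hence $\|e^{-tH}f_q-f_q\|^2\le C\ell_j\|f\|_\infty^2$. Also $\cE^q(e^{-tH}f_q)\le\|f\|^2/t$. By \eqref{liminf}, any weak limit point $g$ of $e^{-tH}f_q$ satisfies $\cE^\theta(g)<\infty$, and $\|g-f\|^2\le C\ell_j\|f\|_\infty^2$. This proves density, and completes the proof of Theorem \ref{T1}.

Now assume also that $\cE^\theta(f)<\infty$, and put $g_{q,j}=\big(\frac{1-e^{-tH}}{tH}\big)^{1/2}f_q$. By the spectral theorem,
\[
\cE^q(g_{q,j})=t^{-1}\langle f_q,(1-e^{-tH})f_q\rangle,\qquad\|g_{q,j}-f_q\|^2\le t\,\cE^q(g_{q,j}).
\]
The first quantity is the one estimated in Proposition \ref{short}. Letting $j=j(q)\to\infty$ slowly gives the second condition of (B3) for bounded $f$, and then for all $f$ by truncation.

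By (B3), $e^{-tH}E_q$ converges strongly to the semigroup of $X^\theta$ for every $t\ge0$. Let $\varphi$ be a bounded continuous function of point configurations in $(0,L]$. Under our embedding, $\varphi(q\eta)$ converges boundedly and almost surely to $\varphi$. The Markov property now gives the convergence of the finite dimensional distributions.

\subsection{Tightness}
Let $d_H$ be the Hausdorff distance. By the third bound in \eqref{cross2}, a site with gap at least $2\ell$ at time $0$ is newly vacant at time $h/\G$ with probability at most $Cq\,(h\,r(\ell)/\G)^2$. Summing over sites and using reversibility,
\[
\P\big(d_H(Z_0,Z_h)\ge2q\ell\big)\le C\,(h\,r(\ell)/\G)^2 .
\]
Take $h=2^{-m}$ and $\ell=\lceil e^{-c\sqrt m}/q\rceil$ with $c$ small. By \eqref{unif} the right side is at most $C2^{-3m/2}$.

Fix $T$ and $m_0$. By stationarity, outside an event of probability $CT2^{-m_0/2}$, every dyadic increment of order $m\ge m_0$ in $[0,T]$ is at most $2e^{-c\sqrt m}+2q$. Since $\G\ge c\,(q/2)^K$, there is $m_1=O(\log^2q)$ with $2^{-m_1}\le q^3\G^2$. With probability $1-O(Tq)$ no dyadic interval of order $m_1$ contains two clock rings in $[1,L/q]$. A single flip moves $Z$ by at most $q$. By chaining, on these events
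\[
\sup_{s,t\le T,\ |s-t|\le2^{-m_0}}d_H(Z_s,Z_t)\le C\sum_{m\ge m_0}e^{-c\sqrt m}+Cq\,m_1 .
\]
The state space is compact. So the laws of $Z$ are tight, and all limit points have continuous paths. Together with Section \ref{S6fdd}, this proves Theorem \ref{T2}.\qed

\section{Relaxation time and dependence on the phase: proofs}
\subsection{Proof of Theorem \ref{T3}}
We claim that, for $L'<L$,
\begin{equation}\label{sandwich}
\limsup_{q\downarrow0}r(\lfloor L/q\rfloor)/\G\le\gap^\theta(L)\le\liminf_{q\downarrow0}r(\lfloor L'/q\rfloor)/\G .
\end{equation}
The first inequality holds because exponential decay of the variance passes to strong limits of semigroups. For the second, put $N'=\lfloor L'/q\rfloor$ and $f=\sum_{N'<x\le N}S_x$. By Lemma \ref{spec}, $f$ has mean zero, $\|f\|^2\le L$ and $\|e^{tH}f\|\le e^{t\,r(N')/\G}\|f\|$. Therefore
\[
q(N-N')\,p^N=|\langle f,\1_{\{\emptyset\}}\rangle|\le\sqrt L\,e^{t\,r(N')/\G}\,\var\big(e^{-tH}\1_{\{\emptyset\}}\big)^{1/2}.
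\]
As $q\downarrow0$, the left side tends to $(L-L')e^{-L}$, and the last factor has a limit which is at most $e^{-t\gap^\theta(L)}$. Letting $t\to\infty$ proves \eqref{sandwich}.

The function $\gap^\theta(\cdot)$ is non-increasing, and \eqref{sandwich} gives the finite volume statement at each of its continuity points. By Corollary \ref{rates}, $\gap^\theta(L)\le C\bar w(L)$.

For a lower bound, apply Proposition \ref{lower} with $B=1$ to $S_\ell$ on $[1,\ell]$. The pair $(\{\ell\},\ell)$ is admissible and has gradient one, while $\cD(S_\ell)\le q\,r(\ell)$. So $r(\ell)\ge c\,p^\ell W_k(\ell)$. By \eqref{Wlim} and \eqref{sandwich},
\begin{equation}\label{gaplow}
\gap^\theta(L)\ge c\,e^{-L}\max_{j\ge n_1}w_j(L)>0 .
\end{equation}

Finally let $q\ell\ge1$. Apply (B2) with $N=\lfloor3\ell/2\rfloor$, and average over $\lfloor\sqrt{q\ell}\rfloor$ disjoint intervals $(a,b]\subset(\ell/2,\ell]$, each of length at least $c\sqrt{q\ell}/q$. This gives $\trel(\lfloor3\ell/2\rfloor)\le(1+C/\sqrt{q\ell})\,\trel(\ell)$ with an absolute constant $C$. By iteration, for $L\ge2$,
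\[
\trel(\lfloor L/q\rfloor)\le\trel\le(1+C/\sqrt L)\,\trel(\lfloor L/q\rfloor).
\]
In particular $\G\trel$ stays bounded. Letting $q\downarrow0$, and then $L\to\infty$ along continuity points, we obtain $\gap^\theta>0$ and $\G\trel\to1/\gap^\theta$.\qed

\subsection{Proof of Theorem \ref{T4}}
The first assertion follows from \eqref{gaplow}, \eqref{sandwich} and Corollary \ref{rates}, whose constants are uniform for $L\le1$.

Suppose that $X^\theta$ and $X^{\theta'}$ agree up to a constant change of time, and let $\bar w'$ be the analogue of $\bar w$ for $\theta'$. Then $\log\bar w-\log\bar w'$ is bounded near zero. By \eqref{owner}, $\log\bar w$ has slope $-2^{\theta+j}$ on $I_j$. On the same interval $\log\bar w'$ consists of boundedly many affine pieces, with slopes in $-2^{\theta'+\mathbb Z}$. If $\theta-\theta'\notin\mathbb Z$, the two slopes differ by at least $c\,2^j$ on one such piece of length at least $c\,j2^{-j}$. The difference of the logarithms then changes by at least $cj$ on this piece, which is a contradiction.\qed

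\appendix
\section{The sequence $V$}
The recursion \eqref{Vdef} is a nonlinear relative of the recursion for binary partitions, whose asymptotics contain a similar log-periodic term \cite{dB}. We need only the following local information.

\begin{lemma}\label{V}
Equation \eqref{Vdef} has a unique positive solution, and it is strictly increasing. Moreover:
\begin{enumerate}[(i)]
\item as $z\to\infty$, $\log\big(V(tz)/V(z)\big)=(1+o(1))\log_2z\,\log t+o(1)$, uniformly in $t\in[1,2]$;
\item as $z\to\infty$, $V(2z)\sim\pi zV(z)/\log_2z$;
\item there is $c_0>0$ such that, for every integer $z\ge1$, the probability weights
\[
P_z(a)=\frac{4V(a)}{V(z)}\Big(\frac{V(z-a)}{V(a)+V(z-a)}\Big)^2,\qquad0\le a\le z,
\]
have mean at most $\frac z2\big(1-2c_0/\log_2(2z)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $z\ge1$, the number $v=V(z)$ solves $v-\frac{4v}{1+v}=2\sum_{0<a<z}V(a)\ser V(z-a)$. The left side is negative on $(0,3)$ and increases from $0$ to $\infty$ on $[3,\infty)$. Existence, uniqueness and monotonicity follow by induction.

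For real $z$ let $I(z)=2\int V(a)\ser V(z-a)\,da$. This function is affine between integers and equals $V(z-1)$ at integers. Hence
\begin{equation}\label{A1}
V(z-1)\le I(z)\le V(z).
\end{equation}

\emph{Lower bound in (i).} Fix $t\ge1$. Suppose that $V(ta+b)\ge t^mV(a)$ for all real $a$. A change of variables gives $I(tz+2b)\ge t^{m+1}I(z)$. By \eqref{A1}, $V(tz+2b+t)\ge t^{m+1}V(z)$ for all $z$. Starting from $m=b=0$, we obtain
\[
V\big(t(z+2^m)\big)\ge t^mV(z)\qquad\text{for all }m\ge0,\ t\ge1 .
\]
Take $m=\lfloor\log_2(z/\log^2z)\rfloor$. Then, uniformly in $t\ge1$,
\begin{equation}\label{A2}
\log\big(V(tz)/V(z)\big)\ge m\log t-m2^m/z\ge(1-o(1))\log_2z\,\log t-o(1).
\end{equation}

\emph{Upper bound in (i).} Let $z$ be an integer and $z'=\lceil z/2\rceil$. In the sum defining $V(z)$, increase $z-a$ by one if $a<z'$, and increase $a$ by one otherwise. This produces all terms of the sum for $V(z+1)$ except one, which is at most $V(z')$. The unchanged entries are at most $V(z')$, and $x\ser y'-x\ser y$ increases with $x$ when $y'\ge y$. So in each of the two groups the increments add up, by telescoping, to at most $V(z')$. Thus $V(z+1)-V(z)\le6V(z')$. By \eqref{A2},
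\begin{equation}\label{A3}
V(z+1)\le(1+z^{-1/2})V(z)\qquad\text{for large }z .
\end{equation}
Fix a small $\delta>0$. By \eqref{A2}, the region $|a-z/2|>\delta z$ contributes at most $2zV((\frac12-\delta)z)\le z^{-c}V(z)$ to $I(z)$, where $c=c(\delta)$. Let $\Delta(z)=\log(V(tz)/V(z))$. By \eqref{A1}, \eqref{A3} and a change of variables,
\[
\Delta(z)\le\log t+Cz^{-c}+\sup_{|a-z/2|\le\delta z}\Delta(a).
\]
Iterate this until the argument drops below $\log z$, and then use \eqref{A3}. We get
\[
\Delta(z)\le\Big(\frac{\log z}{\log(2/(1+2\delta))}+C\sqrt{\log z}\Big)\log t+o(1).
\]
Since $\delta$ is arbitrary, (i) follows.

\emph{Proof of (ii).} By \eqref{A1} and \eqref{A3}, $V(2z)\sim I(2z)$. Substitute $a=z+yz/\log_2z$ in $I(2z)$. By (i), the integrand divided by $V(z)$ tends to $1/(2\cosh y)$ and is bounded by $Ce^{-c|y|}$. Dominated convergence gives (ii).

\emph{Proof of (iii).} Pairing $a$ with $z-a$ shows that the weights sum to one, and that
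\[
\frac z2-\sum_aa\,P_z(a)=\frac4{V(z)}\sum_{a<z/2}\big(V(a)\ser V(z-a)\big)\,\frac{V(z-a)-V(a)}{V(z-a)+V(a)}\,\Big(\frac z2-a\Big).
\]
All terms are positive, which settles bounded $z$. For large $z$, by (i) and (ii), the terms with $z/\log_2z\le z/2-a\le2z/\log_2z$ contribute at least $cz/\log z$.
\end{proof}

\end{document}
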